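\documentclass[12pt,oneside,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3cm,right=3cm,top=2cm,bottom=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\T}{\mathcal T}
\newcommand{\hM}{\widehat M}
\newcommand{\hW}{\widehat W}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Locally Conformally Flat Manifolds with Nonnegative Scalar Curvature:
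Handlebodies, Shapes, and Smooth Classification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n\ge3$ we classify, up to diffeomorphism, the complete simply
connected locally conformally flat (LCF) $n$-manifolds with nonnegative scalar
curvature. Their diffeomorphism types correspond bijectively to the shapes of
compact metric spaces of dimension at most $(n-2)/2$. In particular, two such
manifolds are diffeomorphic as soon as they are properly homotopy equivalent,
and no exotic $\R^4$ occurs. For general, possibly infinitely generated,
fundamental groups, we prove that the manifold bounds a locally finite
hyperbolic handlebody with handles of index at most $n/2$, provided that the
holonomy is purely loxodromic or that the scalar curvature is positive and
decays slowly. Bounded geometry is not assumed. Finally, we classify the
manifolds with torsion-free convex cocompact holonomy $\Gamma$ by the group, a
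class in $\widetilde{KO}(B\Gamma)$, and the shape of the conformal boundary over
$B\Gamma$.
\end{abstract}

\tableofcontents

\section{Introduction}

Kuiper \cite{Ku} proved that the round sphere is conformally the only closed
simply connected locally conformally flat (LCF) manifold. This paper treats the
corresponding classification problem for complete manifolds. A curvature
hypothesis is needed, because every open parallelizable $n$-manifold immerses in
$\R^n$ and hence carries a complete LCF metric. We work under the classical
hypothesis of nonnegative scalar curvature. Throughout, $n\ge3$, Riemannian
manifolds are smooth and connected, and complete manifolds may be closed.

Let $(M^n,g)$ be complete and LCF with $\Sc_g\ge0$. The Liouville theorem of
Schoen and Yau \cite{SY}, completed in \cite{LUY,CL}, gives
$M=\Omega/\Gamma$, where $\Omega\subset S^n$ is a simply connected domain and
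the holonomy group $\Gamma\cong\pi_1(M)$ is Kleinian. The \emph{conformal
boundary} $K:=S^n\setminus\Omega$ satisfies \cite{SY,MQ}
\begin{equation}\label{eq:dim}
 \dim_{\mathcal H}K\le\frac{n-2}{2}.
\end{equation}

Yau \cite[Problems~2 and~36]{Ya} asked for a description of the groups and the
domains that arise in conformally flat geometry. The analytic side of the
question concerns the sets $K$ whose complements carry complete metrics of a
given scalar curvature; see Karakhanyan \cite{Ka} for the scalar-flat case and
Li and Zhang \cite{LZ} for the constant positive case. The topological side asks
for the smooth manifolds $M$. For closed manifolds with positive scalar
curvature (PSC) in dimensions three and four, see Izeki \cite{Iz1}, Hamilton
\cite{Ha}, and Chen, Tang, and Zhu \cite{CTZ}.

For open manifolds, Deng \cite{De} recently brought shape theory into the
subject. For $n\ge4$ he shows that a simply connected $M$ is homeomorphic to
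$\R^n$ if it is $\lfloor(n-2)/2\rfloor$-connected at infinity and $K$ satisfies
the small loops condition. He also constructs contractible examples that are not
Euclidean. Our first theorem gives the complete list of simply connected
examples. Recall that shape is Borsuk's extension of homotopy type from
polyhedra to arbitrary compact metric spaces.

\begin{maintheorem}\label{thm:A}
Let $M_1^n$ and $M_2^n$ be complete, simply connected, locally conformally flat
manifolds with nonnegative scalar curvature and conformal boundaries $K_1$ and
$K_2$. The following are equivalent:
\begin{enumerate}
\item[(1)] $M_1$ and $M_2$ are diffeomorphic;
\item[(2)] $M_1$ and $M_2$ are properly homotopy equivalent;
\item[(3)] $K_1$ and $K_2$ have the same shape.
\end{enumerate}
A compact metric space is homeomorphic to the conformal boundary of such a
manifold if and only if its covering dimension is at most $(n-2)/2$, and the
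metric can then be chosen with $\Sc\ge1$.
\end{maintheorem}

Thus the diffeomorphism types are in bijection with the shapes of compacta of
dimension at most $(n-2)/2$. The empty set corresponds to $S^n$ and the point to
$\R^n$. The case of a point gives the optimal Euclidean rigidity theorem.

\begin{maincorollary}\label{cor:B}
A complete, open, simply connected, locally conformally flat $n$-manifold with
nonnegative scalar curvature is diffeomorphic to $\R^n$ if and only if it is
$\lfloor(n-2)/2\rfloor$-connected at infinity. In particular, no exotic $\R^4$
admits a complete locally conformally flat metric with nonnegative scalar
curvature.
\end{maincorollary}

This removes the small loops condition from \cite[Theorem~E]{De} and replaces
homeomorphism by diffeomorphism. Exotic $\R^4$'s had been excluded under the
additional assumptions of bounded geometry and uniformly positive scalar
curvature \cite{Hu,De}.

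The proof of Theorem~\ref{thm:A} starts from the fact that \eqref{eq:dim}
restricts the embedding of $K$, and not only its topology. In the topological
category this observation goes back to Luukkainen and V\"ais\"al\"a; see
\cite{Va}. We show that $K$ is an intersection of smooth handlebodies of low
index. We then carry out, with smooth isotopies, the alternating construction
behind the complement theorems of Chapman \cite{Ch} and others
\cite{GS,HR,Ve,IS}. Those theorems produce homeomorphisms. The smooth version
below also covers dimension four.

We next allow a fundamental group. The group $\Gamma$ acts isometrically on the
hyperbolic ball $B=B^{n+1}$, and $M$ is the boundary of the orbifold
\[
 W:=(\overline B\setminus K)/\Gamma,
\]
which we call the \emph{hyperbolic filling} of $M$. If $\Gamma$ is torsion-free,
then $W$ is an aspherical manifold.

\begin{maintheorem}\label{thm:C}
There is a constant $\Theta_n$ with the following property. Let $(M^n,g)$ be a
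complete locally conformally flat manifold with nonnegative scalar curvature.
Suppose that either
\begin{enumerate}
\item[(i)] $\Sc_g>0$, and $\Sc_g\ge\Theta_n\,d_g(x_0,\cdot)^{-2}$ outside a
compact set, for some $x_0\in M$; or
\item[(ii)] every nontrivial element of $\Gamma$ is loxodromic.
\end{enumerate}
Then $W$ is diffeomorphic to a locally finite orbifold handlebody whose handles
have index at most $n/2$.
\end{maintheorem}

Consequently $M$ is obtained from a disjoint union of spherical orbifolds by a
locally finite family of surgeries of codimension at least $n/2+1$. Condition
(i) includes all metrics with $\Sc_g\ge1$. Neither bounded geometry nor finite
generation of $\Gamma$ is assumed. The bound $n/2$ is sharp, and the conclusion
can fail when neither (i) nor (ii) holds; see Remark~\ref{rem:sharp}.

For the proof, the conformal factor of $g$ is extended to a positive
eigenfunction on $B$. Its Hessian is controlled by a trace inequality of the
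type used by Besson, Courtois, and Gallot \cite{BCG}; compare also Nayatani
\cite{Na}. Connell, McReynolds, and Wang \cite{CMW} used Morse theory for such
functions to bound the cohomological dimension of $\Gamma$, assuming
subexponential growth. That argument describes the open manifold $B/\Gamma$. To
describe its boundary $M$, one must also keep every gradient line in a compact
part of $W$. We obtain barriers for ascending lines from the completeness of
$g$. Barriers for descending lines come from the curvature bound in case (i),
and from a uniform orbit count on the thick part in case (ii).

Our last theorem combines the two methods. Let $\Lambda\subset K$ be the limit
set of $\Gamma$, and suppose that $\Gamma$ is torsion-free and convex cocompact.
Then $\hW:=(\overline B\setminus\Lambda)/\Gamma$ is a compact model of
$B\Gamma$, and
\[
 M=\hM\setminus F,\qquad \hM:=\partial\hW,\qquad F:=(K\setminus\Lambda)/\Gamma.
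\]
Let $\tau\in\widetilde{KO}(\hW)$ be the stable class of $T\hW$, which is also
the class of the flat bundle defined by $\Gamma\subset O(n+1,1)$. Let
$\iota\colon F\to\hW$ be the inclusion.

\begin{maintheorem}\label{thm:D}
Let $M_1^n$ and $M_2^n$ be complete locally conformally flat manifolds with
nonnegative scalar curvature and torsion-free convex cocompact holonomy. The
following are equivalent:
\begin{enumerate}
\item[(1)] $M_1$ and $M_2$ are diffeomorphic;
\item[(2)] there is a proper homotopy equivalence $f\colon M_1\to M_2$ with
$f^*TM_2$ stably isomorphic to $TM_1$;
\item[(3)] there are a homotopy equivalence $\theta\colon\hW_1\to\hW_2$ and a
shape equivalence $\alpha\colon F_1\to F_2$ such that $\theta^*\tau_2=\tau_1$
and $\iota_2\alpha=\theta\iota_1$ as shape morphisms.
\end{enumerate}
For $n\le7$, the condition on tangent bundles in \textup{(2)} can be omitted.

Moreover, suppose that $\hM$ has a conformal PSC metric, as it does whenever $M$
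is noncompact. Then every homotopy class of maps to $\hW$ from a compact metric
space of dimension at most $(n-2)/2$ is the class of $\iota$ for some complete
LCF manifold with $\Sc\ge1$ and holonomy $\Gamma$.
\end{maintheorem}

Closed LCF manifolds with PSC have convex cocompact holonomy \cite{Iz2}. When
the fundamental group is torsion-free, Theorem~\ref{thm:D} therefore classifies
them together with all their subdomains that carry complete conformal metrics
of nonnegative scalar curvature. For $n\ge5$, the comparison of the compact
fillings is Wall's argument for stable thickenings \cite{Wa}, which Belegradek
\cite{Be} has applied to convex cocompact groups. We do not obtain a
classification for other holonomy groups; see Question~\ref{q}.

\paragraph*{Organization of the Paper.}
Section~\ref{sec:handles} proves Theorem~\ref{thm:C}.
Section~\ref{sec:shape} contains the smooth complement theorem.
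Section~\ref{sec:realization} constructs metrics with a prescribed conformal
boundary. Section~\ref{sec:classification} proves Theorems~\ref{thm:A}
and~\ref{thm:D} and Corollary~\ref{cor:B}.

\section{Handle decompositions of hyperbolic fillings}\label{sec:handles}

In the whole paper we put
\[
 s:=\frac{n-2}{2},\qquad m:=\Bigl\lfloor\frac n2\Bigr\rfloor,\qquad
 k:=m-1,\qquad p:=\frac{n+2}{n-2}=1+\frac2s.
\]
Thus $k=\lfloor s\rfloor$, $s\le m-\frac12$, and $2k+2\le n$. The conformal
Laplacian is $L_g=-\frac{4(n-1)}{n-2}\Delta_g+\Sc_g$, so that $v^{2/s}g$ has
scalar curvature $v^{-p}L_gv$. We use the following known results.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item[(a)] \textup{\cite{SY,LUY,CL}} The developing map of a complete LCF
$n$-manifold with nonnegative scalar curvature is injective, and its image is
dense in $S^n$.
\item[(b)] \textup{\cite[Theorem~1.3]{MQ}} Let $F$ be a nowhere dense compact
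subset of a closed Riemannian $n$-manifold $Z$. If $Z\setminus F$ has a complete
conformal metric with nonnegative scalar curvature, then
$\dim_{\mathcal H}F\le s$.
\end{enumerate}
\end{theorem}

In this section $M=\Omega/\Gamma$ is complete with $\Sc_g\ge0$. Since $\Gamma$
acts freely and properly on $\Omega$, its limit set lies in $K$. Hence $\Gamma$
acts properly on $\overline B\setminus K$, and the singular set of $W$ is
disjoint from $M$. Objects on $W$ are identified with $\Gamma$-invariant objects
on $\overline B\setminus K$.

\begin{definition}
A handle of index $i$ and dimension $l$ is a quotient $(D^i\times D^{l-i})/G$,
with $G\subset O(i)\times O(l-i)$ finite, attached along
$(\partial D^i\times D^{l-i})/G$. A \emph{$q$-handlebody} is obtained from the
empty set by attaching a finite, or infinite and locally finite, sequence of
handles of index at most $q$, and rounding corners. For manifolds, all the
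groups $G$ are trivial.
\end{definition}

Derivatives and norms on $\Int W$ refer to the hyperbolic metric $g_H$. Let
$\T(h)$ be the minimum of the traces of $\nabla^2h$ on $(m+1)$-dimensional
tangent subspaces. Where $\T(h)>0$, the Hessian has at most $m$ nonpositive
eigenvalues. The operator $\T$ is superadditive, and
$\T(\lambda\circ h)\ge\lambda'(h)\T(h)$ for convex nondecreasing $\lambda$. In
particular, for a positive function $G$ and $0<a\le1$,
\begin{equation}\label{eq:power}
 \T(-G)\ge cG\quad\Longrightarrow\quad\T(-G^a)\ge ac\,G^a.
\end{equation}

\medskip
\noindent\textit{Strategy of the proof.}
Proposition~\ref{prop:morse} reduces Theorem~\ref{thm:C} to finding a function
$h$ with $\T(h)>0$ that increases toward $M$ and oscillates unboundedly at
infinity. Lemma~\ref{lem:extension} provides the two functions from which $h$ is
built in case (i). Lemmas~\ref{lem:count} and~\ref{lem:barrier} provide the
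additional terms needed in case (ii).

\subsection{Morse Theory with Barriers}

Fix a smooth vector field $X_0$ on $W$ that points strictly outward along $M$.
We write $\Fr$ for the topological frontier in $W$.

\begin{proposition}\label{prop:morse}
Let $h\colon W\to\R$ be continuous, and smooth on $\Int W$. Assume:
\begin{enumerate}
\item[(H1)] at each critical point, $\nabla^2h$ has at most $q$ nonpositive
eigenvalues;
\item[(H2)] $X_0h>0$ at all interior points of some neighborhood of $M$;
\item[(H3)] for every compact $A\subset W$ and every $T>0$ there are compact
sets $D^+,D^-\supset A$ with $h>T$ on $\Fr D^+$ and $h<-T$ on $\Fr D^-$.
\end{enumerate}
Then $W$ is diffeomorphic to a $q$-handlebody.
\end{proposition}

If $W$ is compact, (H3) holds with $D^\pm=W$.

\begin{proof}
The hypotheses persist under perturbations that are small in the strong $C^2$
topology of $\Int W$. Morse functions on an orbifold are dense in this topology
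and have equivariant Morse charts \cite{Was,He}. So we may assume that $h$ is
Morse, with indices at most $q$. Choose a smooth vector field $X$ on $W$ that
equals $X_0$ near $M$, satisfies $Xh>0$ at all noncritical interior points, and
has the form $X=(-a,b)$ in Morse charts in which $h=\mathrm{const}-|a|^2+|b|^2$.
By (H2), a compact set contains only finitely many critical points.

Apply (H3) with $T>\max_A|h|$. A path that starts in $A$ stays in $D^-$ if $h$
is nondecreasing along it, and stays in $D^+$ if $h$ is nonincreasing. This has
three consequences. First, every backward trajectory converges to a critical
point. Second, each critical point is reached by chains of trajectories from
only finitely many others. We can therefore list the critical points as
$z_1,z_2,\dots$ so that a nonconstant trajectory from $z_i$ to $z_j$ exists only
if $i<j$. Third, the stable manifolds $S_j$ of the $z_j$ form a locally finite
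family. Choose a locally finite family of open sets $O_j\supset S_j$.

We construct compact domains $\varnothing=V_0\subset V_1\subset\cdots$ in
$\Int W$ such that $X$ points strictly outward along $\partial V_j$ and the
critical points in $V_j$ are $z_1,\dots,z_j$. Suppose that $V_{j-1}$ is given.
Every nonconstant trajectory in $S_j$ starts in $\Int V_{j-1}$, so it crosses
$\partial V_{j-1}$ exactly once, transversally. Thus $S_j\setminus\Int V_{j-1}$
is a compact disc, modulo the isotropy group of $z_j$.

Transport the Morse chart at $z_j$ by the flow so that it covers this disc,
keeping the form $X=(-a,b)$. For small $\eta$ and $|b|\le\eta$, transversality
shows that $\partial V_{j-1}$ is a radial graph $|a|=\ell(a/|a|,b)$ in this
chart. The set $\{|b|\le\eta,\ |a|\le\ell\}$ is a handle attached to $V_{j-1}$
with the same index as $z_j$, and $X$ leaves it transversally through the face
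$|b|=\eta$. For index zero it is a small ball. Attach this handle and round the
corner, equivariantly and inside $O_j$. The field $X$ is outward transverse to
both faces at the corner, hence also to the rounded boundary. This defines
$V_j$.

The union $V=\bigcup_jV_j$ is a $q$-handlebody. It is closed in $W$, it contains
all critical points in its interior, and $X$ points outward along $\partial V$.
Every point outside $V$ lies on a trajectory coming from $\partial V$. Such a
trajectory does not return to $V$ and stays in a compact set. It cannot converge
to a critical point, so it reaches $M$ in finite time, transversally. Hence
$W\setminus\Int V\cong\partial V\times[0,1]$, and $W\cong V$.
\end{proof}

\subsection{Extending the Conformal Factor and the Distance}

For $x\in B$ and $\xi\in S^n$, put
$P(x,\xi)=(1-|x|^2)/|x-\xi|^2=e^{-b_\xi(x)}$. The Busemann function $b_\xi$
satisfies $|db_\xi|=1$ and $\nabla^2b_\xi=g_H-db_\xi\otimes db_\xi$. The visual
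metric $g_x:=P(x,\cdot)^2g_{st}$ is a unit round metric on $S^n$, with
normalized volume $\nu_x=P(x,\cdot)^n\nu_0$. Write the lift of $g$ to $\Omega$
as
\[
 u^{2/s}g_{st}=u_x^{2/s}g_x,\qquad u_x=P(x,\cdot)^{-s}u.
\]
By completeness there is a smooth proper function $\psi\colon M\to[1,\infty)$
with $|\nabla\psi|_g\le2$. Lift it to $\Omega$, and define
\[
 \phi(x):=\int_\Omega u_x\,d\nu_x,\qquad
 \rho:=\phi^{1/(n-2)},\qquad
 r(x):=\int_\Omega\sqrt\psi\,d\nu_x.
\]
These functions are $\Gamma$-invariant, since $\gamma^*g_{\gamma x}=g_x$ and
$u_{\gamma x}\circ\gamma=u_x$ for $\gamma\in\Gamma$.

\begin{lemma}\label{lem:extension}
The functions $\phi$ and $r$ are finite and smooth. With $C=C(n)$, the following
hold.
\begin{enumerate}
\item[(a)] There is a nonzero finite positive measure $\mu$ on $S^n$ such that
$\mu_x:=P(x,\cdot)^s\mu$ has mass $\phi(x)$ and satisfies
$\gamma_*\mu_x=\mu_{\gamma x}$. Moreover,
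\begin{equation}\label{eq:hess}
 \nabla^2(-\phi)=s\int\Bigl(g_H-\frac n2\,db_\xi\otimes db_\xi\Bigr)d\mu_x(\xi),
 \qquad \T(-\rho)\ge\frac\rho4.
\end{equation}
\item[(b)] $|\nabla r|+|\nabla^2r|\le C\rho$, and
$\rho(x)^4\int_\Omega\Sc_g\,d\nu_x\le C$.
\item[(c)] Both $r$ and $\rho^2$ extend to $C^1$ functions on $W$. Along $M$ one
has $r=\sqrt\psi$, $\rho^2=0$, and $d(\rho^2)\ne0$.
\item[(d)] The function $\rho+r$ is proper on $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{eq:dim}, $K$ is polar. A nonnegative superharmonic function
extends superharmonically across a closed polar set \cite[Theorem~5.2.1]{AG}.
Applying this in stereographic charts shows that $u\in L^1(S^n)$ and that the
distribution
\[
 \mu:=\frac{L_{g_{st}}u}{n(n-1)}\,\nu_0
\]
is a nonnegative measure. Since $n-(s+2)=s$, conformal covariance gives
$(L_{g_x}u_x)\nu_x=n(n-1)\mu_x$. This implies equivariance. Pairing with the
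constant function $1$ gives
\[
 \phi(x)=\mu_x(S^n)=\int e^{-sb_\xi(x)}\,d\mu(\xi).
\]
Differentiating twice yields the formula for the Hessian. Hence
$\T(-\phi)\ge s(m+1-\frac n2)\phi\ge\frac s2\phi$, and \eqref{eq:power} with
$a=1/(2s)$ gives the bound for $\rho$.

(b) The function $u_x$ is the Green potential of $\mu_x$ on the round sphere
$(S^n,g_x)$. The kernel is a constant multiple of the chordal distance to the
power $2-n$. It is bounded below by a positive constant and belongs to $L^q$ for
$q<n/(n-2)$. Minkowski's inequality with $q=\max\{1,1/s\}$ gives
\begin{equation}\label{eq:harnack}
 u_x\ge C^{-1}\phi(x),\qquad
 \int u_x^{1/s}\,d\nu_x\le C\phi(x)^{1/s}=C\rho(x)^2.
\end{equation}
The second estimate in (b) follows from
\[
 n(n-1)\phi(x)\ge\int_\Omega\Sc_g\,u_x^p\,d\nu_x
 \ge C^{-p}\phi(x)^p\int_\Omega\Sc_g\,d\nu_x,
\]
because $\phi^{p-1}=\rho^4$.

Next, $|\nabla\psi|_{g_x}\le2u_x^{1/s}$ on $\Omega$. Since
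$\mathcal H^{n-1}(K)=0$, almost every coordinate line misses $K$, so the
truncations $\min\{\psi,T\}$ belong to $W^{1,1}(S^n)$. Apply the Poincar\'e
inequality of $(S^n,g_x)$, use \eqref{eq:harnack}, and let $T\to\infty$. We find
that $\psi$ is integrable and that its $\nu_x$-mean $c$ satisfies
$\int|\psi-c|\,d\nu_x\le C\rho(x)^2$. Therefore
$\int|\sqrt\psi-\sqrt c|\,d\nu_x\le C\rho(x)$. Now differentiate
\[
 r(y)-\sqrt c=\int(\sqrt\psi-\sqrt c)\,e^{-n(b_\xi(y)-b_\xi(x))}\,d\nu_x(\xi)
\]
once and twice at $y=x$.

(c) Use half-space coordinates $(z,y)\in\R^n\times[0,\infty)$ centered at a
point of $\Omega$, and write $g=v^{2/s}|dz|^2$. Then
\[
 y^{-s}\phi=c_1\int_{\R^n}
 \frac{v(z+y\zeta)\,d\zeta}{(1+|\zeta|^2)^{(n+2)/2}},
 \qquad
 r=c_2\int_{\R^n}\frac{\sqrt{\psi(z+y\zeta)}\,d\zeta}{(1+|\zeta|^2)^n}.
\]
Split $v$ and $\sqrt\psi$ into a smooth compactly supported part and a part that
vanishes near the origin. The first parts give $C^1$ functions up to $y=0$,
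since both kernels have finite first moments. The second parts give $y^2$,
respectively $y^n$, times functions that are smooth near the origin. Thus $r$
and $y^{-s}\phi$ are $C^1$, with boundary values $\sqrt\psi$ and a positive
multiple of $v$. Finally, $\rho^2=y\,(y^{-s}\phi)^{1/s}$.

(d) Fix $R$, and choose a compact set $A\subset\Omega$ with
$\{\sqrt\psi\le3R\}\subset\Gamma A$. Suppose that $x\in B$ satisfies $r(x)\le R$
and $\phi(x)\le R$. By Markov's inequality there is $\xi\in\Omega$ with
$\sqrt{\psi(\xi)}\le3R$ and $u_x(\xi)\le3R$. After translating $(x,\xi)$ by an
element of $\Gamma$, we have $\xi\in A$. Then
\[
 P(x,\xi)^s=\frac{u(\xi)}{u_x(\xi)}\ge\frac{\min_Au}{3R}=:a^s.
\]
So $x$ belongs to the set of $x'\in\overline B$ with $a|x'-\xi|^2\le1-|x'|^2$
for some $\xi\in A$. This set is compact and meets $S^n$ exactly in $A$. Its
image in $W$ is compact and contains $\{r\le R,\ \phi\le R\}$.
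\end{proof}

By (c), $X_0r$ is locally bounded on $W$, whereas $X_0(-\rho)\to+\infty$ at
every point of $M$.

\subsection{Counting Orbit Points from the Thick Part}

In this subsection we assume (ii). Fix $o\in B$ and a number $\varepsilon_0>0$
below the Margulis constant. Call $x\in B$ \emph{thick} if
$d_H(x,\gamma x)>\varepsilon_0$ for all $\gamma\ne1$. Balls $B(x,R)$ are closed
hyperbolic balls, and constants may now depend on $\Gamma$ and $o$. We have
\begin{equation}\label{eq:sullivan}
 \#\{\gamma:d_H(o,\gamma o)\le R\}\le Ce^{sR}.
\end{equation}
For non-elementary $\Gamma$, this is Sullivan's orbit estimate \cite{Su} for a
group with an invariant conformal density of dimension $s$, here $(\mu_x)$. An
elementary $\Gamma$ is trivial or infinite cyclic, and its orbits grow at most
linearly.

We need an estimate that is uniform in the center of the ball. It has a larger
exponent, but one that is still less than $m$:
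\[
 \sigma:=\frac{n(n-2)}{2(n-1)},\qquad s<\sigma<\frac{n-1}2\le m.
\]

\begin{lemma}\label{lem:count}
For every $\eta>0$ there is $C$ such that
$\#(\Gamma o\cap B(x,R))\le Ce^{(\sigma+2\eta)R}$ for all thick $x$ and all
$R\ge0$.
\end{lemma}

\begin{proof}
Assume that $S:=\Gamma o\cap B(x,R)$ is nonempty. Choose a ball $B(y,R')$ that
maximizes $e^{-\eta R'}\#(S\cap B(y,R'))$, and put $S':=S\cap B(y,R')$. Then
$R'\le R$ and $\#S\le e^{\eta R}\#S'$. Fix $L$ with $e^{-\eta L}\le\frac12$. If
$R'\le L$, then $\#S'\le C$ by \eqref{eq:sullivan}, and we are done. Assume
$R'>L$. By maximality, no ball of radius less than $R'$ contains $S'$, and a
ball of radius $R'-L$ contains at most half of $S'$.

Fix $c$ such that hyperbolic triangles are $c/2$-slim. If $w$ is within $c/2$ of
a segment $[a,z]$, then
\begin{equation}\label{eq:slim}
 d_H(z,w)\le d_H(z,a)-d_H(a,w)+c.
\end{equation}

We first claim that
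\begin{equation}\label{eq:depth}
 d_H(x,y)\le R-R'+2c.
\end{equation}
Otherwise there is $w\in[x,y]$ with $d_H(y,w)>c$ and $d_H(x,w)>R-R'+c$. For
$z\in S'$, the point $w$ is within $c/2$ of $[x,z]$ or of $[y,z]$. In both cases
\eqref{eq:slim} gives $d_H(z,w)<R'$, contradicting maximality.

Put $L':=L+2c$. We next claim that $[z,z']$ meets $B(y,L')$ for at least half of
the pairs $(z,z')\in S'\times S'$. Fix $z$, and suppose that $[z,z']$ misses
this ball. The point $w\in[y,z]$ with $d_H(y,w)=L+c$ is then within $c/2$ of
$[y,z']$, so $d_H(z',w)\le R'-L$ by \eqref{eq:slim}. Since $w$ depends only on
$z$, this happens for at most half of the points $z'$. The claim follows.

Write a pair as in the claim in the form $(\gamma o,\gamma\beta o)$. Then
$d_H(o,\beta o)\le2R'$, and $\gamma^{-1}y$ lies within $L'$ of $[o,\beta o]$.
Cover that neighborhood of the segment by at most $2R+2$ balls of radius $L'+1$.
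Together with \eqref{eq:sullivan}, this gives
\[
 (\#S')^2\le C(1+R)e^{2sR'}N,\qquad
 N:=\#\{\gamma:d_H(y,\gamma y)\le2L'+2\}.
\]
There are two bounds for $N$. Since $y$ lies within $R'$ of $\Gamma o$,
\eqref{eq:sullivan} gives $N\le Ce^{2sR'}$. Also, the points $\gamma x$ for the
elements counted by $N$ are $\varepsilon_0$-separated and lie within
$d_H(x,y)+2L'+2$ of $y$. Comparing volumes and using \eqref{eq:depth} gives
$N\le Ce^{n(R-R')}$. Hence
\[
 (\#S')^2\le C(1+R)\min\bigl\{e^{2(n-2)R'},\,e^{nR-2R'}\bigr\}
 \le C(1+R)e^{2\sigma R}.
\]
The last step is the geometric mean with weights $\frac1{n-1}$ and
$\frac{n-2}{n-1}$.
\end{proof}

\begin{lemma}\label{lem:barrier}
For every compact $A\subset W$ there are a compact set $D\supset A$ and a
bounded continuous function $w\ge0$ on $W$, smooth on $\Int W$, such that
\[
 w=0\text{ on }A,\qquad w>0\text{ on }\Fr D,\qquad \T(w)\ge0,
\]
and $X_0w\ge0$ at all interior points of a neighborhood of $M$.
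\end{lemma}

\begin{proof}
Fix $t\in(\sigma,m)$, and put
\[
 G(x):=\sum_{z\in\Gamma o}\bigl(\cosh d_H(x,z)\bigr)^{-t},\qquad
 \rho_1:=G^{1/(2t)}.
\]
The series converges by \eqref{eq:sullivan}. A function
$E=\cosh d_H(\cdot,z)$ satisfies $\nabla^2E=Eg_H$ and $|dE|<E$, so
$\T(-E^{-t})\ge t(m-t)E^{-t}$. Since $2t>1$, \eqref{eq:power} gives
$\T(-\rho_1)\ge\frac12(m-t)\rho_1$. In the ball model,
\[
 G(x)=(1-|x|^2)^t\sum_{z\in\Gamma o}
 \frac{(1-|z|^2)^t}{\bigl((1-|x|^2)(1-|z|^2)+2|x-z|^2\bigr)^t}.
\]
The last sum is smooth and positive on $\overline B\setminus K$, because the
orbit accumulates only in $K$. Thus $\rho_1^2$ is a smooth defining function
for $M$ in $W$.

Choose a compactly supported function $\beta\ge0$, smooth up to the boundary of
$W$, with $\beta=1$ on $A$. Its hyperbolic Hessian has norm $O(\rho_1^2)$, so
$\T(-\beta-b\rho_1)\ge0$ for a large constant $b$. Let $\lambda$ be smooth,
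convex, zero on $(-\infty,-1]$, and positive elsewhere. Put
\[
 w:=\lambda(-\beta-b\rho_1).
\]
Then $0\le w\le\lambda(0)$, $w=0$ on $A$, $\T(w)\ge0$, and $X_0w\ge0$ near $M$.

The zero set of $w$ lies in $\supp\beta\cup\{\rho_1\ge1/b\}$. By
Lemma~\ref{lem:count} with $\sigma+2\eta<t$, we have $G(x)\to0$ as
$d_H(x,\Gamma o)\to\infty$ through thick points. The zero set is therefore
contained in the union of a compact set $A'\supset A$ and the thin part.

By (ii) and the Margulis lemma, the components of the thin part are compact
tubes. They are locally finite in $\Int W$. They are also locally finite in $W$,
since all interior points near a point of $\Omega$ are thick. The union of $A'$
with the finitely many tubes that meet it thus has a compact neighborhood $D$
disjoint from all other tubes. Then $w>0$ on $\Fr D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
In each case we verify the hypotheses of Proposition~\ref{prop:morse} with
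$q=m$.

\smallskip\noindent\emph{Case (i).}
Choose $\psi\ge d_g(x_0,\cdot)$. After adding a large constant to $\psi$, we
have $\Sc_g\ge\Theta_n\psi^{-2}$ everywhere. Jensen's inequality gives
$\int\Sc_g\,d\nu_x\ge\Theta_nr(x)^{-4}$, so Lemma~\ref{lem:extension}(b) yields
$\rho\le(C/\Theta_n)^{1/4}r$. Let $\varepsilon=\varepsilon(n)\in(0,1)$ be small,
and choose $\Theta_n$ so that $\rho\le\varepsilon r/2$. Then $r$ is proper by
Lemma~\ref{lem:extension}(d). Put
\[
 h:=\varepsilon r\sin(\log r)-\rho.
\]
The Hessian of the first term has norm at most
$2\varepsilon(|\nabla^2r|+|\nabla r|^2/r)\le C(n)\varepsilon\rho$. By
\eqref{eq:hess}, $\T(h)>0$ for small $\varepsilon$, which gives (H1).
Lemma~\ref{lem:extension}(c) gives (H2). On the level $\{r=R\}$ we have
$h\ge\varepsilon R/2$ if $\sin(\log R)=1$, and $h\le-\varepsilon R$ if
$\sin(\log R)=-1$. Suitable sublevel sets of $r$ therefore satisfy (H3).

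\smallskip\noindent\emph{Case (ii).}
Put $h_0:=-\rho-\varepsilon r$, with $\varepsilon>0$ so small that $\T(h_0)>0$.
By Lemma~\ref{lem:extension}, $h_0$ satisfies (H2) and tends to $-\infty$ at
infinity in $W$. We choose inductively an exhaustion of $W$ by compact sets
$A_j$, and functions $h_j$ with $h_j-h_0$ bounded.

Given $A_j$ and $h_{j-1}$, let $w_j$ and $D_j$ be supplied by
Lemma~\ref{lem:barrier} for $A_j$. Choose $a_j>0$ so large that
\[
 h_j:=h_{j-1}+a_jw_j>j\quad\text{on }\Fr D_j.
\]
Since $h_j\to-\infty$ at infinity, there is an arbitrarily large compact
neighborhood $A_{j+1}$ of $D_j$ with $h_j<-j$ on $\Fr A_{j+1}$.

The sum $h:=h_0+\sum_ja_jw_j$ is locally finite and equals $h_j$ on $A_{j+1}$.
It satisfies $\T(h)>0$ and (H2). The sets $D_j$ and $A_{j+1}$ give (H3).
\end{proof}

\begin{remark}\label{rem:sharp}
The product $\mathbb H^m\times S^{n-m}$ is conformal to $S^n\setminus S^k$ and
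has nonnegative scalar curvature. Its filling $\R^m\times D^{n+1-m}$ has
$H_c^m\ne0$, so handles of index $m$ are needed.

A flat torus shows that some hypothesis beyond $\Sc_g\ge0$ is necessary. For
$n\ge7$, positivity does not suffice either. On $T^{n-3}\times\R^3$, the metric
$(1+|z|^2)^{-1/(2s)}g_{\mathrm{flat}}$, where $z\in\R^3$, is complete. Its
scalar curvature is positive and comparable to $d_g(x_0,\cdot)^{-2}$ at
infinity. The filling is homotopy equivalent to $T^{n-3}$, and $n-3>m$.
\end{remark}

\section{Shapes and smooth complements}\label{sec:shape}

In this section $Z$ is a closed smooth $n$-manifold. Call a compact set
$F\subset Z$ \emph{small} if $\mathcal H^m(F)=0$. This property is invariant
under diffeomorphisms. Since $s<m$, the sets in Theorem~\ref{thm:known}(b) are
small.

We use two standard descriptions of shape morphisms \cite[Chapter~I]{MS}. Shape
morphisms between compact subsets of manifolds are the morphisms between their
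systems of open neighborhoods in the pro-homotopy category. Shape morphisms from
a compact metric space to a manifold are the homotopy classes of maps.

\begin{theorem}[Smooth complement theorem]\label{thm:complement}
Let $X,Y\subset Z$ be small compact sets. Suppose that $\alpha\colon X\to Y$ is
a shape equivalence that commutes with the inclusions into $Z$. Then
$Z\setminus X$ and $Z\setminus Y$ are diffeomorphic.
\end{theorem}

\noindent\textit{Strategy of the proof.}
Lemma~\ref{lem:small} encloses a small set in a $k$-handlebody.
Lemma~\ref{lem:isotopy} replaces homotopies of this handlebody by ambient
isotopies. As in \cite{Ch,GS}, the two sets are then moved alternately into
shrinking neighborhoods of each other.

\begin{lemma}\label{lem:small}
Let $F\subset Z$ be small, and let $U\supset F$ be open.
\begin{enumerate}
\item[(a)] The pair $(U,U\setminus F)$ is $(n-m)$-connected.
\item[(b)] Some compact $k$-handlebody in $U$ is a neighborhood of $F$.
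\end{enumerate}
\end{lemma}

\begin{proof}
Choose a compact smooth domain $A\subset U$ with $F\subset\Int A$. Take vector
fields $E_1,\dots,E_l$, supported in $\Int A$, that span the tangent spaces near
$F$. For $a\in\R^l$, let $\varphi_a$ be the time-one flow of $\sum a_iE_i$.

Let $f\colon Q\to Z$ be smooth, with $\dim Q\le n-m$. We claim that
$\varphi_a(F)\cap f(Q)=\varnothing$ for almost all small $a$. For small $a$ and
$x$ near $F$, the solutions $(a,x,z)$ of $\varphi_a(x)=f(z)$ form a manifold.
Its projection to $x$ is a submersion with fibers of dimension at most $l-m$.
The part over $F$ is therefore covered by countably many Lipschitz images of
subsets of $F\times[0,1]^{l-m}$. This product is $\mathcal H^l$-null, so the
projection of that part to $\R^l$ is null. This proves the claim.

For (a), smooth a given map $(D^j,\partial D^j)\to(U,U\setminus F)$ with
$j\le n-m$, and compose it with $\varphi_{ta}^{-1}$, $0\le t\le1$, for a generic
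small $a$.

For (b), take a self-indexing Morse function $h$ on $A$ that has $\partial A$ as
its regular top level. The ascending manifolds of the critical points of index
at least $m$ have dimension at most $n-m$. Choose $a$ so that $\varphi_a(F)$
misses them. Extend the descending flow $\Psi_t$ to a flow with compact support
in $U$. By compactness, some $\Psi_T$ carries $\varphi_a(F)$ into the interior
of the $k$-handlebody $H=\{h\le k+\frac12\}$. Then $(\Psi_T\varphi_a)^{-1}(H)$
is the required neighborhood.
\end{proof}

\begin{lemma}\label{lem:isotopy}
Let $N$ be a compact manifold of dimension $l$ that is a $q$-handlebody, and let
$U$ be an $l$-manifold without boundary.
\begin{enumerate}
\item[(a)] Suppose that $l\ge2q+1$. Every map $f\colon N\to U$ with $f^*TU$
stably isomorphic to $TN$ is homotopic to an embedding.
\item[(b)] Suppose that $l\ge2q+2$ and $N\subset U$. Let $V\subset U$ be open,
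and let $f\colon N\to V$ be homotopic in $U$ to the inclusion. Then there is a
compactly supported diffeomorphism $\varphi$ of $U$ such that
$\varphi(N)\subset V$ and $\varphi|_N\simeq f$ in $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a Morse function that defines the handle structure, and let $S\subset N$ be
the union of its descending manifolds. The set $S$ is compact and is a finite
union of submanifolds of dimension at most $q$. The descending flow $\Psi_t$
isotopes $N$ into any neighborhood of $S$.

We use the immersion theorem of Hirsch and Phillips \cite{Ph}. Since $N$ has no
closed component, the differential is a weak homotopy equivalence from the space
of immersions $N\to U$ to the space of bundle maps $TN\to TU$ that are fiberwise
isomorphisms.

(a) Since $l>q$, stable isomorphism gives $f^*TU\cong TN$. So $f$ is homotopic
to an immersion $f_1$. Since $2q<l$, multijet transversality makes $f_1$
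injective on $S$ after a small perturbation. Then $f_1$ is injective near $S$,
and $f_1\Psi_T$ is an embedding for large $T$.

(b) Cover the homotopy from the inclusion to $f$ by fiberwise isomorphisms,
starting with the identity. Apply the immersion theorem first with target $V$
and then with target $U$. We obtain a regular homotopy $f_t\colon N\to U$ from
the inclusion to an immersion $f_1\colon N\to V$ that is homotopic to $f$ in
$V$.

Since $2q+1<l$, a small perturbation of the family removes all solutions of
$f_t(x)=f_t(y)$ with $x\ne y$ in $S$. The perturbed $f_0$ is an embedding
isotopic to the inclusion. The immersion $(x,t)\mapsto(f_t(x),t)$ is injective
on the compact set $S\times[0,1]$, hence near it. For large $T$, the maps
$f_t\Psi_T$ are therefore embeddings, and the inclusion is isotopic to
$f_1\Psi_T$. The isotopy extension theorem gives $\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complement}]
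Let $a,b$ be diffeomorphisms of $Z$, and let $U\subset Z$ be open. Call
$(a,b,U)$ \emph{matched} if $a(X)\cup b(Y)\subset U$ and $(b|_Y)\alpha=a|_X$ as
shape morphisms $X\to U$. This condition is symmetric in $X$ and $Y$, because
$\alpha$ is invertible. By hypothesis, $(\mathrm{id},\mathrm{id},Z)$ is matched.

Suppose that $(a,b,U)$ is matched and that $V$ is open with
$b(Y)\subset V\subset U$. The shape morphism
$(b|_Y)\alpha a^{-1}\colon a(X)\to V$ is represented by a map $f$, which is
homotopic in $U$ to the inclusion. Since $U$ and $V$ are absolute neighborhood
retracts, the map and the homotopy extend over a neighborhood of $a(X)$. By
Lemma~\ref{lem:small}(b), we may take this neighborhood to be a $k$-handlebody.
Since $n\ge2k+2$, Lemma~\ref{lem:isotopy}(b) gives a diffeomorphism $\varphi$
supported in $U$ such that $(\varphi a,b,V)$ is matched.

Apply this step and its symmetric version alternately. We obtain matched triples
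$(a_j,b_j,U_j)$ with the following properties. The sets $U_j$ decrease, and
$a_{j+1}a_j^{-1}$ and $b_{j+1}b_j^{-1}$ are supported in $U_j$. For odd $j$, the
set $b_j^{-1}(U_j)$ lies within $1/j$ of $Y$. For even $j$, the set
$a_j^{-1}(U_j)$ lies within $1/j$ of $X$.

Put $A_j:=a_j^{-1}(Z\setminus U_j)$ and $B_j:=b_j^{-1}(Z\setminus U_j)$. These
compact sets increase, and their interiors exhaust $Z\setminus X$ and
$Z\setminus Y$. The diffeomorphism $b_j^{-1}a_j$ maps $A_j$ onto $B_j$ and
agrees on $A_j$ with $b_{j+1}^{-1}a_{j+1}$. These maps therefore define a
diffeomorphism $Z\setminus X\to Z\setminus Y$.
\end{proof}

The next lemma recovers the shape of a small set from its complement. Let
$\mathbf F=\{U\}$ be the system of open neighborhoods of $F$, and let
$\mathbf E=\{U\setminus F\}$. The second system consists of the complements of
the compact subsets of $Z\setminus F$. It is therefore an invariant of proper
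homotopy type. Let $j\colon\mathbf E\to\mathbf F$ be given by the inclusions.

\begin{lemma}\label{lem:end}
If $F$ is small, there is a unique pro-homotopy morphism
$\varsigma\colon\mathbf F\to\mathbf E$ with $j\varsigma=\mathrm{id}$. If
$F_1\subset Z_1$ and $F_2\subset Z_2$ are small and
$e\colon\mathbf E_1\to\mathbf E_2$ is an isomorphism, then $j_2e\varsigma_1$ is
a shape equivalence $F_1\to F_2$.
\end{lemma}

\begin{proof}
Since $n-m\ge k+1$, Lemma~\ref{lem:small}(a) shows that
$[Q,U\setminus F]\to[Q,U]$ is bijective for every complex $Q$ of dimension at
most $k$. Passing to limits, composition with $j$ is a bijection
\[
 \operatorname{Hom}(\mathbf Q,\mathbf E)\longrightarrow
 \operatorname{Hom}(\mathbf Q,\mathbf F)
\]
for every inverse system $\mathbf Q$ of such complexes. By
Lemma~\ref{lem:small}(b), $\mathbf F$ is isomorphic to such a system. This gives
$\varsigma$. By injectivity, $\varsigma j\beta=\beta$ for every
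$\beta\colon\mathbf Q\to\mathbf E$. Taking $\beta=e\varsigma_1$, we get
\[
 (j_1e^{-1}\varsigma_2)(j_2e\varsigma_1)=j_1e^{-1}e\varsigma_1=\mathrm{id}.
\]
The other composite is the identity for the same reason.
\end{proof}

\section{Uniformly PSC metrics with prescribed boundary}\label{sec:realization}

This section shows that covering dimension is the only topological restriction
on a conformal boundary. Existence theorems for a given subset of the sphere
appear in \cite{Ka,De,LZ}. Here we are free to choose the embedding, which
allows a short direct argument.

\begin{theorem}\label{thm:realization}
Let $(Z^n,g_0)$ be closed with $\Sc_{g_0}>0$, and let $X$ be a nonempty compact
metric space with $\dim X\le k$. Every map $X\to Z$ is homotopic to an embedding
$e$ such that $Z\setminus e(X)$ has a complete metric, conformal to $g_0$, with
$\Sc\ge1$.
\end{theorem}

\begin{proof}
Write $L=L_{g_0}$, and call a positive function $v$ a \emph{supersolution} if
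$Lv\ge v^p$. Convex combinations of supersolutions are supersolutions, and so
are their multiples by constants in $(0,1]$.

\smallskip\noindent\emph{Step 1 (submanifolds).}
Let $S\subset Z$ be a finite union of closed smooth submanifolds of dimension at
most $k$. We construct a distributional supersolution $v\in L^1(Z)$, smooth off
$S$, for which $v^{2/s}g_0$ is complete on $Z\setminus S$. By taking averages,
it suffices to treat one submanifold, of dimension $i\le s$.

Let $t$ be the distance from $S$, put $\ell=\log(1/t)$, and consider the profile
$w=t^{-s}\ell^{-s/2}$, which also occurs in the critical case of \cite{De}.
Since $\Delta t=(n-i-1)/t+O(1)$,
\[
 -\Delta w=\frac w{t^2}\left[\Bigl(s-\frac s{2\ell}\Bigr)
 \Bigl(s-i+\frac s{2\ell}\Bigr)-\frac s{2\ell^2}+O(t)\right]
 \ge\frac{cw}{t^2\ell}=cw^p
\]
for small $t$ and some $c>0$. Cut $w$ off away from $S$, add a large constant,
and multiply by a small constant. Since $\Sc_{g_0}>0$, this gives a
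supersolution $v$ on $Z\setminus S$. We have
$\varepsilon^{-2}\int_{\{\varepsilon<t<2\varepsilon\}}v\to0$ as
$\varepsilon\to0$, so cutting off test functions shows that the inequality holds
distributionally on $Z$. The metric is complete because
$w^{1/s}=t^{-1}\ell^{-1/2}$ is not integrable at $t=0$.

\smallskip\noindent\emph{Step 2 (smoothing).}
The heat operator $e^{-\delta L}$ has a positive kernel and satisfies
$e^{-\delta L}1\le1$. By Jensen's inequality, the smooth function
$v_\delta:=e^{-\delta L}v$ satisfies
\[
 Lv_\delta\ge e^{-\delta L}(v^p)\ge v_\delta^p.
\]
Moreover, $v_\delta\to v$ in $C^\infty_{\mathrm{loc}}(Z\setminus S)$ as
$\delta\to0$.

\smallskip\noindent\emph{Step 3 (a generic embedding).}
Let $\mathcal G_j\subset C(X,Z)$ consist of the maps $e$ whose fibers have
diameter less than $1/j$ and for which there are a smooth supersolution $v$ on
$Z$ and an open set $O\supset e(X)$ such that:
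\begin{itemize}
\item $\overline O$ lies in the open $1/j$-neighborhood of $e(X)$;
\item $\|v\|_{C^j(Z\setminus O)}<1$;
\item the $v^{2/s}g_0$-distance from $e(X)$ to $Z\setminus O$ exceeds
$j\,2^{j/s}$.
\end{itemize}
The set $\mathcal G_j$ is open, since the same $v$ and $O$ work for nearby maps.

We show that it is dense. Using nerves of fine covers, approximate a given map
by $f\circ\kappa$. Here $\kappa$ maps $X$ to a finite complex $Q\subset\R^N$ of
dimension at most $k<N$, with fibers of diameter less than $1/j$, and $f$ is a
smooth map from a neighborhood of $Q$ to $Z$. After a fine subdivision, each
simplex lies in a small closed smooth submanifold of the same dimension whose
image under $f$ has diameter less than $1/(3j)$. Since $2k<n$, a small
perturbation of $f$ embeds each of these submanifolds and is injective on $Q$.

Put $e=f\circ\kappa$. Let $S$ be the union of the image submanifolds that meet
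$e(X)$, and let $O$ be the open $1/(2j)$-neighborhood of $e(X)$. Then
$e(X)\subset S\subset O$. Take $v$ from Step~1, scaled so that
$\|v\|_{C^j(Z\setminus O)}<\frac12$. By completeness, the distance from
$Z\setminus O$ to a sufficiently small neighborhood of $S$ is as large as we
wish. Hence $v_\delta$ has the required properties for small $\delta$, and
$e\in\mathcal G_j$.

\smallskip\noindent\emph{Step 4 (the metric).}
By Baire's theorem, there is $e\in\bigcap_j\mathcal G_j$ so close to the given
map that the two are homotopic. It is an embedding. Let $v_j$ be the associated
supersolutions, and put $u:=\sum_{j\ge1}2^{-j}v_j$. The series converges in
$C^\infty_{\mathrm{loc}}(Z\setminus e(X))$, and
$Lu\ge\sum_j2^{-j}v_j^p\ge u^p$ there. So $u^{2/s}g_0$ has $\Sc\ge1$. Since
$u^{1/s}\ge2^{-j/s}v_j^{1/s}$, a divergent path in $Z\setminus e(X)$ has length
at least $j$ for all large $j$. The metric is therefore complete.
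\end{proof}

\section{Smooth classification of LCF manifolds}\label{sec:classification}

Let $(M,g)$ be complete and LCF, with $\Sc_g\ge0$ and torsion-free convex
cocompact holonomy. We use the notation $\hW$, $\hM$, $F$, and $\tau$ of the
introduction. By \eqref{eq:dim}, the sets $F\subset\hM$ and $\Lambda\subset S^n$
are small.

\subsection{The Compact Filling}

\begin{proposition}\label{prop:compact}
The manifold $\hM$ has a conformal metric with nonnegative scalar curvature, and
one with PSC if $F\ne\varnothing$. The manifold $\hW$ is an $m$-handlebody. For
$n=4$, it is a $1$-handlebody or a linear $D^3$-bundle over a closed hyperbolic
surface.
\end{proposition}

\begin{proof}
Write $g=v^{2/s}g_0$ with $g_0$ smooth on $\hM$. As in
Lemma~\ref{lem:extension}(a), $L_{g_0}v$ is a nonnegative measure on $\hM$.
Pairing it with a positive first eigenfunction $\varphi_1$ shows that the first
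eigenvalue $\lambda_1$ of $L_{g_0}$ is nonnegative. If $\lambda_1=0$, then
$L_{g_0}v=0$, so $v$ is smooth on $\hM$ and completeness forces
$F=\varnothing$. The metric $\varphi_1^{2/s}g_0$ proves the first assertion.

By Lemma~\ref{lem:small}(a), $S^n\setminus\Lambda$ is simply connected, so $\hW$
is the hyperbolic filling of $\hM$. Apply Lemma~\ref{lem:extension} to the new
metric on $\hM$. Since $\hW$ is compact, Proposition~\ref{prop:morse} applies to
$h=-\rho$ with $q=m$.

Now let $n=4$, so that $s=1$. If every critical point of $-\rho$ has at most one
nonpositive Hessian eigenvalue, we may take $q=1$. Otherwise, at some critical
point $x$, \eqref{eq:hess} shows that the nonnegative form
$\phi(x)^{-1}\int db_\xi\otimes db_\xi\,d\mu_x$ has two eigenvalues at least
$\frac12$. Its trace is $1$, so it has rank two. Hence $\supp\mu$ lies in the
boundary of a hyperbolic plane $\Pi$ through $x$. Since
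$\int db_\xi\,d\mu_x=0$, a support with at most two points would give rank one.
So the $\Gamma$-invariant set $\supp\mu$ determines $\Pi$, and $\Gamma$
preserves $\Pi$.

The restriction of $\phi=\int P(\cdot,\xi)\,d\mu(\xi)$ to $\Pi$ is harmonic. It
attains a positive maximum on $\Pi/\Gamma$, because $\phi$ vanishes on the
boundary of the compact manifold $\hW$. It is therefore constant, and
$\Pi/\Gamma$ is closed. Nearest-point projection to $\Pi$ identifies $\hW$ with
the normal disc bundle of this surface.
\end{proof}

\begin{proposition}\label{prop:thickening}
A homotopy equivalence $\theta\colon\hW_1\to\hW_2$ with
$\theta^*\tau_2=\tau_1$ is homotopic to a diffeomorphism.
\end{proposition}

\begin{proof}
Suppose that $n\ge5$. We follow Wall \cite{Wa}. Since $n+1\ge2m+1$,
Lemma~\ref{lem:isotopy}(a) represents $\theta$ by an embedding into
$\Int\hW_2$. Put $C:=\hW_2\setminus\Int\hW_1$. The inclusions
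$\hM_i\subset\hW_i$ induce isomorphisms on $\pi_1$. By van Kampen's theorem, so
do $C\subset\hW_2$ and the two inclusions $\hM_i\subset C$. Excision gives
$H_*(C,\hM_1;\mathbb Z\Gamma_2)=0$, and duality gives
$H_*(C,\hM_2;\mathbb Z\Gamma_2)=0$. Thus $C$ is an $h$-cobordism. The group
$\Gamma_2$ is torsion-free and word hyperbolic, so its Whitehead group vanishes
\cite{BLR}. By the $s$-cobordism theorem, $C$ is a product, and the assertion
follows.

Suppose that $n\le4$. A closed surface group is not free. So, by
Proposition~\ref{prop:compact}, both fillings are $1$-handlebodies or both are
disc bundles. Since they are aspherical, it suffices to realize $\theta$ on
fundamental groups.

In the first case, cancel all but one of the $0$-handles. The $1$-handles then
give a basis of the fundamental group. Handle slides, together with reordering
and reversing handles, realize all Nielsen transformations. Hence $\hW_2$ has a
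decomposition whose basis is the image under $\theta$ of the basis for $\hW_1$.
Corresponding handles have the same value of $w_1$, so there is a diffeomorphism
that matches them.

In the second case, $\theta$ is induced by a diffeomorphism of the base
surfaces. The two rank-three bundles correspond stably, because
$\theta^*\tau_2=\tau_1$. They are then isomorphic, since the rank exceeds the
dimension of the base.
\end{proof}

\subsection{The Classification Theorems}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
By Proposition~\ref{prop:compact}, $\hW$ has the homotopy type of an $m$-complex
and is obtained from a collar of $\hM$ by attaching handles of index at least
$n+1-m\ge m+1$. Together with Lemma~\ref{lem:small}(a), this shows that
\begin{equation}\label{eq:conn}
 (\hW,\hM)\ \text{and}\ (\hW,M)\ \text{are $m$-connected.}
\end{equation}
In particular, the identity of $\hW$ deforms into $M$. Restriction to $M$ is
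therefore injective on cohomology and on $\widetilde{KO}$.

The implication (1)$\Rightarrow$(2) is clear.

Assume (2). Since $\pi_1(M_i)=\pi_1(\hW_i)$ and the fillings are aspherical,
there is a homotopy equivalence $\theta\colon\hW_1\to\hW_2$ with
$\theta|_{M_1}\simeq f$ in $\hW_2$. The classes $\theta^*\tau_2$ and $\tau_1$
agree on $M_1$, hence on $\hW_1$. If the $M_i$ are closed, both $F_i$ are empty
and (3) holds. Otherwise, $f$ induces an isomorphism
$e\colon\mathbf E_1\to\mathbf E_2$ with $\iota_2j_2e=\theta\iota_1j_1$. By
Lemma~\ref{lem:end}, $\alpha:=j_2e\varsigma_1$ is a shape equivalence, and
\[
 \iota_2\alpha=\theta\iota_1j_1\varsigma_1=\theta\iota_1.
\]
This proves (3).

Suppose that $n\le7$ and that $f$ is any proper homotopy equivalence. By Wu's
formula in compactly supported cohomology, $f$ preserves Stiefel--Whitney
classes. So $\theta^*\tau_2$ and $\tau_1$ have the same $w_1$ and $w_2$. These
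classes determine a stable real bundle over a complex of dimension $m\le3$.
Hence $\theta^*\tau_2=\tau_1$, and the preceding argument again gives (3).

Assume (3). By Proposition~\ref{prop:thickening}, we may identify $\hW_1$ with
$\hW_2$ smoothly so that $\theta$ is the identity. Then $\alpha$ commutes with
the inclusions into $\hW$. By Lemma~\ref{lem:small}(b), $\mathbf F_1$ is
isomorphic to a system of complexes of dimension at most $m-1$. So
\eqref{eq:conn} shows that $\alpha$ also commutes with the inclusions into
$\hM$. Theorem~\ref{thm:complement} gives (1).

For the last assertion, let $X$ be a nonempty compact metric space with
$\dim X\le k$. A map $X\to\hW$ factors up to homotopy through a $k$-complex, so
by \eqref{eq:conn} it is homotopic to a map into $\hM$.
Theorem~\ref{thm:realization} gives an embedding in this homotopy class whose
complement has a complete conformal metric with $\Sc\ge1$. The image is small by
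Theorem~\ref{thm:known}(b). By Lemma~\ref{lem:small}(a), the complement is
connected and has the same fundamental group, and hence the same holonomy, as
$\hM$. The empty space is realized by $\hM$ itself.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Apply Theorem~\ref{thm:D} with $\Gamma$ trivial. Then $\hW=\overline B$,
$\hM=S^n$, and $F=K$. Domains in $S^n$ are stably parallelizable, so the bundle
conditions are vacuous. This gives the equivalences and the realization. The
dimension condition is necessary by \eqref{eq:dim}, since covering dimension is
at most Hausdorff dimension.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Here $M$ is called $k$-connected at infinity if every neighborhood of infinity
$E$ contains another one, $E'$, such that all maps $S^i\to E'$ with
$0\le i\le k$ are null-homotopic in $E$. The space $\R^n$ has this property.

Conversely, assume that $M$ has it. Induction over skeleta gives, for each $E$,
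a smaller $E'$ such that every map from a $k$-complex to $E'$ is null-homotopic
in $E$. By Lemma~\ref{lem:end}, the identity of the neighborhood system of $K$
factors through the neighborhoods of infinity. By Lemma~\ref{lem:small}(b), this
system is isomorphic to one of $k$-complexes. Hence every neighborhood $U$ of
$K$ contains a smaller one that is null-homotopic in $U$. This says that $K$ has
the shape of a point. Apply Theorem~\ref{thm:A} to $M$ and flat $\R^n$. An
exotic $\R^4$ is $1$-connected at infinity, which gives the last assertion.
\end{proof}

Theorem~\ref{thm:A} also applies to universal covers, with no restriction on
torsion.

\begin{corollary}
Two closed LCF $n$-manifolds with PSC have diffeomorphic universal covers if and
only if the Gromov boundaries of their fundamental groups have the same shape.
This holds, in particular, if the groups are quasi-isometric.
\end{corollary}

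\begin{proof}
In case (i) of the proof of Theorem~\ref{thm:C}, the function $r$ is proper. For
closed $M$ it is also bounded, so $W$ is compact. Since $W$ is open in the
connected space $(\overline B\setminus\Lambda)/\Gamma$, the two coincide. Thus
$K=\Lambda$ and $\Gamma$ is convex cocompact, as shown by Izeki \cite{Iz2}.
Hence $K$ is homeomorphic to the Gromov boundary of $\Gamma$, and
Theorem~\ref{thm:A} applies to the universal covers.
\end{proof}

Our arguments leave the following cases open.

\begin{question}\label{q}
Does the equivalence of \textup{(1)} and \textup{(2)} in Theorem~\ref{thm:D}
hold for all purely loxodromic holonomy groups? Does Theorem~\ref{thm:C} extend
to every complete LCF manifold with nonnegative scalar curvature if products of
complete flat orbifolds with $[0,\infty)$ are allowed as initial pieces?
\end{question}

\addcontentsline{toc}{section}{\refname}
\end{document}
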